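\documentclass{article}
\usepackage[text={160mm,232mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[bookmarks=true]{hyperref}

\newcommand{\ol}{\overline}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Ki}{K_\infty}
\newcommand{\Ci}{\mathbb C_\infty}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aut}{\mathrm{Aut}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
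\newtheorem{lem}[equation]{Lemma}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}

\title{Curves dominated by Drinfeld modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for each $g\ge 2$, only finitely many curves of genus $g$ over $\FF_q(T)$ are the image of a Drinfeld modular curve $X_1(\fn)$ under a separable morphism. This is the function field form of a conjecture of Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen, and it holds with no restriction on the level or on the characteristic. The proof bounds the height of the image in terms of the degree of the morphism divided by the index of $\Gamma_1(\fn)$, by estimating the expansions of theta functions at a cusp. This bound is optimal up to logarithmic factors.
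\end{abstract}

\section{Introduction}

By the theorem of de Franchis and Severi, a smooth projective curve has separable morphisms onto only finitely many curves of genus at least~$2$; see \cite{Kan86} for a quantitative version in every characteristic. If the source is allowed to vary in a tower, nothing of the sort holds in general, even for targets of a fixed genus.

For the tower of classical modular curves, Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen conjectured that finiteness does hold: for each $g\ge2$, there should be only finitely many curves of genus $g$ over $\QQ$ dominated by some $X_1(N)$, see \cite[Conjecture~1.1]{BGGP05}. They proved this for \emph{new} curves, i.e., those whose differentials pull back to the new part of $S_2(\Gamma_1(N))$, extending the case of genus $2$ treated in \cite{GG03}. Their proof combines the bounds on Hecke eigenvalues with the fact that a curve is determined by the first terms of the expansions of its differentials. In genus $1$ the statement is false, since every elliptic curve over $\QQ$ is modular.

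Here we work over $K=\FF_q(T)$, where the role of $X_1(N)$ is played by the Drinfeld modular curves $X_1(\fn)$, with $\fn\in\FF_q[T]$. Again there are infinitely many targets of genus~$1$, because every elliptic curve over $K$ with split multiplicative reduction at $\infty$ is dominated by one of these curves (see \cite{Dri74} and \cite[Section~8]{GR96}). Composing with Frobenius morphisms turns one target into infinitely many, so the conjecture takes the form of the following question:
\begin{equation*}
\text{are there only finitely many curves of genus $g\ge2$ separably dominated by some $X_1(\fn)$?}
\end{equation*}

The closest results that we know concern special targets. Schweizer determined the hyperelliptic curves $X_0(\fn)$ in \cite{Sch97}. For elliptic curves, Papikian estimated the degree of the optimal parametrization by the Rankin--Selberg method in \cite{Pap02}, and P\'al studied the analogue of the Manin constant in \cite{Pal10}. We know of no earlier finiteness theorem for general targets, even new ones. The argument of \cite{BGGP05} does not carry over directly, because over $K$ two different objects replace the classical cusp forms. Differentials on $X_1(\fn)$ have expansions in characteristic~$p$, whereas the bounds on Hecke eigenvalues concern complex-valued functions on a tree.

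We answer the question affirmatively.

\begin{namedtheorem}[Theorem \ref{thm:finite}]
For each prime power $q$ and each $g\ge2$, there are only finitely many $K$-isomorphism classes of curves $C$ of genus $g$ over $K=\FF_q(T)$ admitting a non-constant separable $K$-morphism $X_1(\fn)\to C$ for some $\fn$.
\end{namedtheorem}

\medskip
This follows from a bound on a naive height $H(C)$ of the target (see Definition \ref{def:height}), which holds for inseparable morphisms too. Let $I(\fn)$ be the index of $\Gamma_1(\fn)$ in $\PGL_2(\FF_q[T])$.

\begin{namedtheorem}[Theorem \ref{thm:height}]
There is a constant $c=c(q,g)$ with the following property. If $\pi\colon X_1(\fn)\to C$ is a non-constant $K$-morphism onto a curve of genus $g\ge2$, and $\nu=\max\{1,\deg\pi/I(\fn)\}$, then
\[
H(C)\le c\,\nu\,(1+\log\nu)^{c}.
\]
\end{namedtheorem}

To pass between the two kinds of cusp forms we use the theta functions of Gekeler and Reversat \cite{GR96}. Their logarithmic derivatives are differentials, and their absolute values at $\infty$ are governed by automorphic forms on the tree. We show that their expansions at a cusp have coefficients integral over $\FF_q[T]$, and that for the theta functions coming from $C$ the leading coefficients have degree at most about $\sqrt{\nu H(C)}$. As in \cite{BGGP05}, we then recover $C$ from truncated expansions, so $H(C)$ itself is at most about $\sqrt{\nu H(C)}$. The main difficulty is uniformity in $\fn$, which may be far larger than the conductor of $C$ and divisible by all small primes. We treat only the ring $\FF_q[T]$, which is the counterpart of the setting of the original conjecture.

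Section \ref{sec:cochains} contains the estimates on automorphic forms, and Section \ref{sec:units} turns them into estimates on expansions at the cusp. In Section \ref{sec:heights} we define the height of a curve and bound it in terms of such expansions. The two theorems are proved in Section \ref{sec:finiteness}.

\subsection*{Notation and conventions}

We fix a power $q$ of a prime $p$ and an integer $g\ge2$. Implied constants, including those in exponents such as $D^{O(1)}$, depend only on $q$ and $g$. We write $\log$ for the logarithm in base $q$ and $\ln$ for the natural one. Curves are smooth, projective and geometrically connected. We denote by $M$ the least power of $p$ larger than $10^4g^2$.

We put $A=\FF_q[T]$, $K=\FF_q(T)$ and $\Ki=\FF_q((T^{-1}))$, with valuation ring $O_\infty$ and $|T|=q$. The field $\Ci$ is the completion of an algebraic closure of $\Ki$, and $\ol K$ is the algebraic closure of $K$ in $\Ci$. The letters $\fn,n,d$ stand for monic elements of $A$, and $\fp$ for a monic prime. The \emph{height} of an element of $\ol K$ is its absolute logarithmic Weil height, normalized so that $T$ has height~$1$. The compact group $\Ki/A$ has Haar measure~$1$.

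We denote by $\Omega=\Ci\setminus\Ki$ the Drinfeld half-plane and by $\cT$ the Bruhat--Tits tree of $\PGL_2(\Ki)$, whose vertices are the discs
\[
v(x,k)=\{z: |z-x|\le q^{-k-1}\},\qquad x\in\Ki,\ k\in\ZZ .
\]
Finally, $\Gamma_1(\fn)$ is the image in $\PGL_2(A)$ of the matrices in $\GL_2(A)$ whose first column is congruent to $\left(\begin{smallmatrix}1\\0\end{smallmatrix}\right)$ modulo~$\fn$.

\section{Harmonic cochains involving few newforms}\label{sec:cochains}

Let $\cH(\fn)$ be the space of complex-valued harmonic cochains on $\cT$ that are invariant under $\Gamma=\Gamma_1(\fn)$ and have finite support modulo $\Gamma$. We use the norm
\[
\|\varphi\|^2=\frac1{I(\fn)}\sum_{e}\frac{|\varphi(e)|^2}{\#\Gamma_e},
\]
where $e$ runs over the non-oriented edges of $\Gamma\backslash\cT$. This norm does not change if $\fn$ is replaced by a multiple, so it is defined on $\cH=\bigcup_\fn\cH(\fn)$. We begin by recalling the standard theory of these spaces.

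Write $\varphi_k(x)$ for the value of $\varphi$ on the edge from $v(x,k)$ to $v(x,k+1)$. Let $\psi(x)$ be a fixed non-trivial character of $\FF_q$ evaluated at the coefficient of $T^{-1}$ in $x$. There is a Fourier expansion (see \cite{Gek95})
\begin{equation}\label{eq:fourier}
\varphi_k(x)=\sum_{\deg n\le k}q^{\deg n-k}\varphi^*(n)\sum_{\epsilon\in\FF_q^\times}\psi(\epsilon nx).
\end{equation}
In particular
\begin{equation}\label{eq:parseval}
\varphi^*(1)=-\varphi_0(T^{-1})\qquad\text{and}\qquad \int_{\Ki/A}|\varphi_k(x)|^2dx\le(q-1)\sum_{\deg n\le k}|\varphi^*(n)|^2 .
\end{equation}
The Rankin--Selberg formula reads
\begin{equation}\label{eq:RS}
\lim_{\sigma\to0^+}\sigma\sum_n|\varphi^*(n)|^2|n|^{-\sigma}=c_q\|\varphi\|^2 .
\end{equation}
The constant $c_q>0$ does not depend on $\fn$, because the stabilizer of $\infty$ in $\Gamma$ does not, and the residue of the Eisenstein series at $\infty$ is inversely proportional to $I(\fn)$.

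Let $V_d\varphi$ be the composition of $\varphi$ with $z\mapsto dz$. Then $(V_d\varphi)^*(n)=\varphi^*(n/d)$, understood as $0$ if $d\nmid n$. Thus $\cH$ is a module over the polynomial ring $\CC[V]$ in the variables $V_\fp$. The elements of $\cH$ are cusp forms on $\GL_2$ over $K$ which are special at $\infty$ (see \cite[Section~4]{GR96}), and the theory of newforms \cite{Cas73} gives an orthogonal decomposition into free modules of rank one
\[
\cH=\bigoplus_f\CC[V]f,
\]
where $f$ runs over the newforms, normalized by $f^*(1)=1$. Each newform takes values in a number field, and $\Aut(\CC)$ permutes the newforms. The function $f^*$ is multiplicative, and
\begin{equation}\label{eq:euler}
L_{f,\fp}(X):=\sum_{k\ge0}f^*(\fp^k)X^k=\frac1{(1-\alpha X)(1-\beta X)}\qquad\text{with }|\alpha|,|\beta|\le|\fp|^{-1/2}.
\end{equation}
If $\fp$ does not divide the level $\fn_f$ of $f$, then $a_\fp(f)=|\fp|f^*(\fp)$ is the eigenvalue of the Hecke operator $T_\fp$, which is a sum of $|\fp|+1$ translations. It is also the trace of Frobenius in a two-dimensional $\ell$-adic representation $\rho_f$ of conductor $\fn_f\infty$, pure of weight $1$, whose restriction at $\infty$ is the special representation (see \cite{Dri74,Del73}).

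\begin{lem}\label{lem:RH}
Let $D\ge q^2$ and let $f\ne f'$ be newforms whose levels have degree at most $D$.
\begin{enumerate}
\item\label{it:dist} For each finite set $\Sigma$ of primes containing those that divide $\fn_f\fn_{f'}$, there is a prime $\fp\notin\Sigma$ with $a_\fp(f)\ne a_\fp(f')$ and $|\fp|=O((D+\#\Sigma)^2)$.
\item\label{it:norm} We have $\|f\|^{-2}=O(\log D)$.
\end{enumerate}
\end{lem}
\begin{proof}
The representation $\rho_f$ is geometrically semisimple, being pure, and has non-trivial unipotent monodromy at $\infty$, so it is geometrically irreducible. If $\rho_f$ and $\rho_{f'}$ were geometrically isomorphic, they would differ by a character of the constant field extension. That character would be trivial, since the two representations agree at the place $\infty$ of degree one, and we would get $f=f'$.

Put $\lambda_f(\fp)=|\fp|^{1/2}f^*(\fp)$. The tensor products of $\rho_f$, $\rho_{f'}$ and their duals have conductors of degree $O(D)$. Hence the trace formula, the Grothendieck--Ogg--Shafarevich formula and Deligne's theorem \cite{Del80} give
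\[
k\sum_{\deg\fp=k}|\lambda_f(\fp)|^2=q^k+O(Dq^{k/2}),\qquad k\sum_{\deg\fp=k}|\lambda_f(\fp)-\lambda_{f'}(\fp)|^2=2q^k+O(Dq^{k/2}).
\]
The primes in $\Sigma$ contribute at most $16k\,\#\Sigma$ to the second expression, which proves Part~\ref{it:dist}. By \eqref{eq:euler} and the first estimate, as $\sigma\to0^+$ we have
\[
\ln\sum_n|f^*(n)|^2|n|^{-\sigma}\ge\sum_\fp\frac{|\lambda_f(\fp)|^2}{|\fp|^{1+\sigma}}-O(1)\ge\sum_{k\ge2\log D}\frac{q^{-k\sigma}}k-O(1)\ge\ln\frac1{\sigma\log D}-O(1),
\]
and Part~\ref{it:norm} follows from \eqref{eq:RS}.
\end{proof}

Next we compare the norm of an oldform $Rf$, for $R\in\CC[V]$, with the $\ell^2$-norm $|R|_2$ of the coefficients of $R$. We write the former as an integral over a torus, as is done for GCD sums in \cite{ABS15,LR17}.

\begin{lem}\label{lem:torus}
There is a constant $c_1\ge q^2$ with the following property. Let $f$ be a newform, let $R\in\CC[V]$ have at most $s\ge1$ terms, and let $Z\ge c_1s^4$. Then
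\[
|R|_2^2\le s^{1/2}(\log Z)^{O(1)}\frac{\|Rf\|^2}{\|f\|^2}\qquad\text{and}\qquad \Big|R\prod_{|\fp|\le Z}L_{f,\fp}(V_\fp)\Big|_2^2\le(\log Z)^{O(1)}\frac{\|Rf\|^2}{\|f\|^2}.
\]
\end{lem}
\begin{proof}
Let $S$ be a finite set of primes containing those that appear in $R$ and those with $|\fp|\le Z$. We let each $V_\fp$, for $\fp\in S$, vary in the unit circle, and we integrate with respect to the probability Haar measure. Put
\[
\kappa_\fp=\int|L_{f,\fp}(V_\fp)|^2,\qquad w_\fp=\kappa_\fp^{-1}|L_{f,\fp}(V_\fp)|^2,\qquad w=\prod_{\fp\in S}w_\fp,\qquad w_Z=\prod_{|\fp|\le Z}w_\fp .
\]
The Dirichlet series in \eqref{eq:RS} for $Rf$ and for $f$ have the same Euler factors outside $S$. Comparing the remaining factors at $\sigma=0$, we get
\[
\frac{\|Rf\|^2}{\|f\|^2}=\int|R|^2w .
\]
By \eqref{eq:euler}, both $\kappa_\fp$ and $\int w_\fp^{-2}$ are $1+O(|\fp|^{-1})$. So $\prod_{|\fp|\le Z}\kappa_\fp$ and $\int w_Z^{-2}$ are at most $(\log Z)^{O(1)}$. Since $\sup|R|\le s^{1/2}|R|_2$, the Cauchy--Schwarz inequality gives
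\[
\int|R|^2w_Z^{-1}\le s^{1/2}|R|_2\int|R|\,w_Z^{-1}\le s^{1/2}(\log Z)^{O(1)}|R|_2^2 .
\]
It also gives $|R|_2^4\le\int|R|^2w_Z\cdot\int|R|^2w_Z^{-1}$, hence
\begin{equation}\label{eq:wZ}
|R|_2^2\le s^{1/2}(\log Z)^{O(1)}\int|R|^2w_Z .
\end{equation}
The Fourier coefficients of $w$ and $w_Z$ differ only at frequencies involving a prime with $|\fp|>Z$. There the coefficient of $w_Z$ is zero, and that of $w$ is $O(Z^{-1/2})$, because each $w_\fp$ is a probability density of the form $1+O(|\fp|^{-1/2})$. Therefore
\[
\Big|\int|R|^2(w-w_Z)\Big|=O(Z^{-1/2}s\,|R|_2^2)\le Z^{-1/2}s^{3/2}(\log Z)^{O(1)}\int|R|^2w_Z .
\]
For $c_1$ large, the factor in front of the last integral is at most $1/2$, so $\int|R|^2w_Z\le2\int|R|^2w$. The first inequality now follows from \eqref{eq:wZ}. The left-hand side of the second is $\prod_{|\fp|\le Z}\kappa_\fp\cdot\int|R|^2w_Z$, so it follows too.
\end{proof}

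We also need two integrality properties. The first is a form of Ihara's lemma \cite{Iha75}, with the usual proof by strong approximation. We call a cochain \emph{integral} if its values are algebraic integers.

\begin{lem}\label{lem:integral}
\begin{enumerate}
\item\label{it:ihara} Let $\varphi^{(0)},\ldots,\varphi^{(r)}\in\cH$ have algebraic values and level prime to $\fp$. If $\sum_kV_\fp^k\varphi^{(k)}$ is integral, then each $\varphi^{(k)}$ is integral.
\item\label{it:gauss} Let $f$ be a newform and let $R\in\CC[V]$ have algebraic coefficients. If $Rf$ is integral, then the coefficients of $R$ are algebraic integers.
\end{enumerate}
\end{lem}
\begin{proof}
We work at one prime of a sufficiently large number field, with residue field $\kappa$. Let $\bA$ be the ring of adeles of $K$. An element of $\cH$ corresponds to a locally constant function with compact support on $\GL_2(K)\backslash\GL_2(\bA)/\Ki^\times$ taking the same values, and $V_\fp$ corresponds to the right translation by $\mathrm{diag}(\fp^{-1},1)\in\GL_2(K_\fp)$. Let $N_j$ be the group of upper unipotent matrices in $\GL_2(K_\fp)$ whose corner entry has valuation at least $-j$. If $F$ is fixed by $N_j$, then $V_\fp F$ is fixed by $N_{j+1}$.

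A non-zero $\kappa$-valued function $F$ of this kind is never fixed by $\SL_2(K_\fp)$. Otherwise, by strong approximation, it would be fixed by $\SL_2(\bA)$, and its support would not be compact.

Suppose that Part~\ref{it:ihara} fails. After scaling, reducing and cancelling a power of $V_\fp$, we get a relation $F_0=-\sum_{k\ge1}V_\fp^kF_k$, with $F_0\ne0$ and all the $F_k$ fixed by the standard maximal compact subgroup of $\GL_2(K_\fp)$. Then $F_0$ is also fixed by $N_1$, hence by $\SL_2(K_\fp)$, a contradiction.

For Part~\ref{it:gauss} we first show that $RF\ne0$ for all $F\ne0$ as above and all non-zero $R\in\kappa[V]$, by induction on the number of variables in $R$. Choose one of these variables and write $R=\sum_kV_\fp^kR_k$, with the $R_k$ free of $V_\fp$. We may assume $R_0\ne0$. An open subgroup of $\GL_2(K_\fp)$ containing all the $N_j$ contains $\SL_2(K_\fp)$, so there is a largest $j$ such that $N_j$ fixes $F$. Pick $h\in N_{j+1}$ with $hF\ne F$. Since $h$ commutes with the $R_k$ and fixes $V_\fp^kF$ for $k\ge1$, we have
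\[
(h-1)RF=R_0(h-1)F\ne0 .
\]
Now write $f=a^{-1}\tilde f$, where $\tilde f$ is integral at our prime and has non-zero reduction. By what we have just shown, the integrality of $(a^{-1}R)\tilde f$ implies that of $a^{-1}R$. Finally, $a=\tilde f^*(1)$ is integral by \eqref{eq:parseval}, so $R$ is integral.
\end{proof}

\begin{defi}\label{def:bounded}
Let $D\ge q^2$. A cochain $\varphi\in\cH$ is \emph{$D$-bounded} if it takes values in $\ZZ$, satisfies $\|\varphi\|^2\le D$, and lies in $\bigoplus_{f\in\cF}\CC[V]f$ for a set $\cF$ of at most $g$ newforms whose levels have degree at most $D$.
\end{defi}

The level of $\varphi$ itself is not bounded in this definition. The next result says that, nevertheless, the Fourier expansion of $\varphi$ is under control near the place where it begins.

\begin{prop}\label{prop:fourier}
For each $D$-bounded $\varphi\ne0$ there is an integer $k_0\ge0$ with the following properties.
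\begin{enumerate}
\item\label{it:count} We have $\varphi^*(n)=0$ if $\deg n<k_0$. For $k\ge k_0$, at most $D^{O(1)}q^{k-k_0}$ polynomials $n$ of degree $k$ satisfy $\varphi^*(n)\ne0$.
\item\label{it:energy} For each $Z\ge D$ we have $\sum_{\deg n\le k_0+\log Z}|\varphi^*(n)|^2\le D(\log Z)^{O(1)}$.
\item\label{it:start} We have $\varphi^*(n)\ne0$ for some $n$ of degree at most $k_0+O(\log D)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\varphi=\sum_{f\in\cF}R_ff$ with $R_f=\sum_dm_{f,d}V_d\ne0$. As $\varphi$ has rational values, $\cF$ is stable under $\Aut(\CC)$, the $m_{f,d}$ are algebraic, and $\tau(m_{f,d})=m_{\tau f,d}$ for $\tau\in\Aut(\CC)$. Let $\mathcal D$ be the set of $d$ such that $m_{f,d}\ne0$ for some $f$. Let $s=\#\mathcal D$, and let $k_0$ be the least degree of an element of $\mathcal D$. We claim that
\begin{equation}\label{eq:sparse}
s\le D^{O(1)}.
\end{equation}

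For $\fp$ not dividing the level of any form in $\cF$, define an operator on $\bigoplus_{f\in\cF}\CC[V]f$ by
\[
\widetilde T_\fp\Big(\sum_kV_\fp^k\varphi^{(k)}\Big)=\sum_kV_\fp^kT_\fp\varphi^{(k)},
\]
where the $\varphi^{(k)}$ have level prime to $\fp$. It acts on $\CC[V]f$ as $a_\fp(f)$, and it preserves integrality by Lemma \ref{lem:integral}, Part~\ref{it:ihara}. Fix $f\in\cF$. For each $f'\ne f$ in $\cF$, Lemma \ref{lem:RH} gives such a prime $\fp=\fp(f')$ with $a_\fp(f)\ne a_\fp(f')$ and $|\fp|=O(D^2)$. Applying the product of the operators $\widetilde T_\fp-a_\fp(f')$ to $\varphi$, we see that $\eta_fR_ff$ is integral, where
\[
\eta_f=\prod_{f'\ne f}\big(a_{\fp(f')}(f)-a_{\fp(f')}(f')\big)\ne0 .
\]
By Lemma \ref{lem:integral}, Part~\ref{it:gauss}, the numbers $\eta_fm_{f,d}$ are algebraic integers. All the conjugates of $\eta_f$ have absolute value at most $D^{O(1)}$, so each non-zero $m_{f,d}$ has a conjugate $m_{\tau f,d}$ of absolute value at least $D^{-O(1)}$. By Lemmas \ref{lem:RH} and \ref{lem:torus}, and because $\sum_f\|R_ff\|^2\le D$, we get
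\[
s\le D^{O(1)}\sum_f|R_f|_2^2\le D^{O(1)}s^{1/2}\big(\log(c_1s^4)\big)^{O(1)},
\]
which proves \eqref{eq:sparse}.

Part~\ref{it:count} follows, because $\varphi^*$ is supported on the multiples of elements of $\mathcal D$.

For Part~\ref{it:energy}, we may replace $Z$ by a bounded power of itself, and so assume $Z\ge c_1s^4$. If $\deg n\le k_0+\log Z$ and $d\in\mathcal D$ divides $n$, then $|n/d|\le Z$. Hence $(R_ff)^*(n)$ is the coefficient of $V_n$ in $R_f\prod_{|\fp|\le Z}L_{f,\fp}(V_\fp)$, and we conclude by Lemmas \ref{lem:RH} and \ref{lem:torus}.

For Part~\ref{it:start}, choose $d_0$ of degree $k_0$ and $f_0$ with $m_{f_0,d_0}\ne0$, and let $f_1,\ldots,f_r$ be the other elements of $\cF$. No other element $d$ of $\mathcal D$ divides $d_0$, so for each of them there is a prime $\fp_d$ that divides $d$ to a higher power than $d_0$. By Lemma \ref{lem:RH} and \eqref{eq:sparse}, we can choose distinct primes $\fp_1,\ldots,\fp_r$, different from all the $\fp_d$, with $f_0^*(\fp_i)\ne f_i^*(\fp_i)$ and $|\fp_i|\le D^{O(1)}$. The only element of $\mathcal D$ dividing $d_0\fp_1\cdots\fp_r$ is $d_0$, so
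\[
\varphi^*\Big(d_0\prod_{i\in S}\fp_i\Big)=\sum_{f\in\cF}m_{f,d_0}\prod_{i\in S}f^*(\fp_i)\qquad\text{for each }S\subset\{1,\ldots,r\}.
\]
A linear combination of these numbers is
\[
\sum_{f\in\cF}m_{f,d_0}\prod_{i=1}^r\big(f^*(\fp_i)-f_i^*(\fp_i)\big)=m_{f_0,d_0}\prod_{i=1}^r\big(f_0^*(\fp_i)-f_i^*(\fp_i)\big)\ne0,
\]
so one of them is non-zero.
\end{proof}

\section{Holomorphic functions near the cusp}\label{sec:units}

Let $e_C$ be the Carlitz exponential, with period $\tilde\pi$, and put $E(z)=e_C(\tilde\pi z)$ and $t=1/E$; see \cite{Gek88}. The function $E$ is additive and identifies $\Ci/A$ with the affine line. It satisfies $|E(z)|=|\tilde\pi z|$ for $|z|<1$. Moreover, $E(T^kz)$ is a monic additive polynomial of degree $q^k$ in $E(z)$. We put
\[
r_0=|\tilde\pi|/q=q^{1/(q-1)},
\]
so that $|E|\le r_0$ on $\Ki$.

In this section we consider holomorphic functions $W$ on $\Omega$ that are $A$-periodic and holomorphic at the cusp $\infty$. Such a function is given by a power series in $t$, convergent for $|t|<1/r_0$. We write $|W|_{x,k}$ for its absolute value at the Gauss point of the disc $v(x,k)$. To an invertible function $u$, van der Put attaches the harmonic cochain $\varphi$ given, up to a sign convention, by
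\[
\varphi_k(x)=\log|u|_{x,k+1}-\log|u|_{x,k};
\]
see \cite[Section~1]{GR96}. If $u(\infty)=1$, then $u$ has no zeros in the disc $|t|<1/r_0$, so $|u|_{x,0}=1$ and
\begin{equation}\label{eq:logu}
\log|u|_{x,k}=\sum_{0\le j<k}\varphi_j(x).
\end{equation}

The first lemma is a form of Jensen's inequality, and the second is a non-archimedean form of the boundary Schwarz lemma.

\begin{lem}\label{lem:jensen}
If $W$ has leading term $ct^m$, then for each $k\ge0$ we have
\[
\log|c|\le\frac m{(q-1)q^k}+\int_{\Ki/A}\log|W|_{x,k}\,dx .
\]
\end{lem}
\begin{proof}
Consider the $A$-periodic function $N(z)=\prod_aW((z+a)/T^k)$, where $a$ runs over $A/T^kA$. The values $E((z+a)/T^k)$ are the roots of a monic polynomial whose constant term is $-E(z)$ and whose other coefficients do not depend on $z$. So their product is $\pm E(z)$, and they all tend to infinity with $E(z)$. Hence $N$ has leading term $\pm c^{q^k}t^m$, and Cauchy's inequality gives
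\[
|c|^{q^k}r_0^{-m}\le|N|_{0,0}=\prod_a|W|_{a/T^k,k}.
\]
The discs $v(a/T^k,k)$ divide $\Ki/A$ into $q^k$ sets of equal measure, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:schwarz}
Let $u$ be invertible, with $u(\infty)=1$ and with cochain $\varphi\ne0$. Let $k\ge0$ be the least integer with $\varphi_k\ne0$. Then the order $m$ of $u-1$ in $t$ satisfies
\[
m\le q^{k+1}\max_x|\varphi_k(x)| .
\]
\end{lem}
\begin{proof}
Let $Y$ be the complement, in the projective line with coordinate $E$, of the images of the open discs $|z-x|<q^{-k-1}$, for $x\in\Ki$. There are finitely many such images, so $Y$ is an affinoid, and its Shilov boundary consists of the images of the Gauss points of the discs $v(x,k)$. At these points $|u|=1$, by \eqref{eq:logu}, and $|E(T^kz)|=r_0$. The function $(u-1)^{q^k}E(T^kz)^m$ is holomorphic on $Y$, including at $t=0$, so the maximum principle gives
\begin{equation}\label{eq:max}
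|u-1|^{q^k}\,|E(T^kz)|^m\le r_0^m\qquad\text{on }Y .
\end{equation}

Choose $x$ with $\varphi_k(x)\ne0$. The reduction $\bar u$ of $u$ at $v(x,k)$ is a rational function of $T^{k+1}(z-x)$. Its divisor is supported on $\PP^1(\FF_q)$, and its multiplicities are, up to sign, the values of $\varphi$ on the edges at $v(x,k)$. So $\bar u$ is non-constant, is regular at infinity, and has degree at most $q\max|\varphi_k|$. The order $\mu$ of $\bar u-1$ at infinity is at most this degree. For $\lambda>1$ close to $1$, at the Gauss point of the disc $|z-x|\le\lambda q^{-k-1}$ we have $|u-1|=\lambda^{-\mu}$ and $|E(T^kz)|=\lambda r_0$. Then \eqref{eq:max} gives $m\le q^k\mu$.
\end{proof}

\begin{prop}\label{prop:leading}
Let $e\ge1$ and let $u_1,\ldots,u_N$, with $N\le M^g$, be invertible functions that are congruent to $1$ modulo $t^e$ and have $D$-bounded cochains. Let $W=\sum_i\lambda_iu_i$, with $\lambda_i\in O_\infty$, have leading term $ct^m$, where $m\le Me$. Then
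\[
\log|c|\le\sqrt D\,(\log D)^{O(1)} .
\]
\end{prop}
\begin{proof}
Put $k=\lceil\log(Me)\rceil$. Since $|W|_{x,k}\le\max_i|u_i|_{x,k}$, Lemma \ref{lem:jensen} gives
\[
\log|c|\le1+\sum_i\int_{\Ki/A}\big|\log|u_i|_{x,k}\big|\,dx .
\]
We bound the integral for one function $u=u_i$, whose cochain $\varphi$ we may assume to be non-zero. Let $k_0$ be given by Proposition \ref{prop:fourier}, and let $k_1$ be the least degree of an $n$ with $\varphi^*(n)\ne0$. By \eqref{eq:fourier}, it is also the least integer with $\varphi_{k_1}\ne0$. By Proposition \ref{prop:fourier} we have $k_1-k_0=O(\log D)$, and there are at most $D^{O(1)}$ non-zero Fourier coefficients in degree $k_1$, each of size at most $D^{O(1)}$. Hence $\max|\varphi_{k_1}|\le D^{O(1)}$. Lemma \ref{lem:schwarz} now gives $e\le q^{k_0}D^{O(1)}$, so that
\[
k\le k_0+O(\log D).
\]
Thus the sum in \eqref{eq:logu} has only $O(\log D)$ non-zero terms, those with $k_0\le j<k$. By \eqref{eq:parseval} and Proposition \ref{prop:fourier}, Part~\ref{it:energy}, each of them has $L^2$-norm at most $\sqrt D(\log D)^{O(1)}$ on $\Ki/A$.
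\end{proof}

\section{Heights of curves}\label{sec:heights}

\subsection{Invariants bounded by the height}

\begin{defi}\label{def:height}
Let $C$ be a curve of genus $g$ over $K$ with a rational point. Its \emph{height} $H(C)$ is the least integer $H\ge1$ such that $C$ is birational over $K$ to a plane curve $\Psi(X,Y)=0$, where $\Psi\in A[X,Y]$ has degree at most $20g$ in each variable and coefficients of degree at most $H$.
\end{defi}

Such a model exists: take two functions whose only poles, at the rational point, have orders $2g$ and $2g+1$. Since $\FF_q$ is finite, there are only finitely many $K$-isomorphism classes of curves of genus $g$ and bounded height.

When $C$ has semistable reduction at $\infty$, we denote by $\delta(C)$ the number of nodes in the geometric fiber at $\infty$ of its minimal regular model.

\begin{lem}\label{lem:conductor}
The conductor of the Jacobian of $C$ has degree $O(H(C))$. If $C$ has semistable reduction at $\infty$, then $\delta(C)=O(H(C))$.
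\end{lem}
\begin{proof}
Put $H=H(C)$ and fix a prime $\ell\ge3$ different from $p$. Let $\mathcal P$ be the affine space over $\FF_q$ of polynomials of degree at most $20g$ in each variable. By spreading out geometric generic fibers and by Noetherian induction, there are finitely many affine varieties $S$, each finite over a locally closed affine subvariety of $\mathcal P$, with the following properties. Their images cover all the points that define a geometrically integral curve of geometric genus $g$. Each $S$ carries a smooth family of curves of genus $g$, fiberwise birational to the family of plane curves, with a full level $\ell$ structure.

The point $\Psi\in\mathcal P(K)$ therefore lifts to a point of some $S$. Its coordinates have height $O(H)$ and generate an extension $L/K$ of degree $O(1)$. So $L$ is generated over $\FF_q$ by $T$, a function of degree $O(1)$, and by boundedly many functions of degree $O(H)$. By repeated use of Castelnuovo's inequality, $L$ has genus $O(H)$.

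The curve $C_L$ is a fiber of the family, so the $\ell$-torsion of its Jacobian is rational and it has semistable reduction everywhere, by \cite[Expos\'e~IX]{SGA7} and \cite{DM69}. Its point in the projective variety $\ol M_g$ has height $O(H)$, by functoriality of heights for $S\to\ol M_g$. Hence its intersection number with the boundary divisor is $O(H)$, that is, the minimal regular model of $C_L$ has $O(H)$ nodes in total. This bounds $\delta(C)$ and the conductor over $L$.

Let $L_s$ be the separable closure of $K$ in $L$. It has the same genus and the same absolute Galois group as $L$, so its discriminant over $K$ has degree $O(H)$. The rational $\ell$-adic Tate module of the Jacobian embeds in the representation induced from its restriction to $L_s$, and the formula for the conductor of an induced representation gives the first statement.
\end{proof}

\subsection{Recovering a curve from its theta functions}\label{sec:recover}

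In this subsection $C$ is a curve of genus $g$ over $K$, with a point $P\in C(K)$, whose Jacobian $J$ has split toric reduction at $\infty$. Then $C$ has semistable reduction at $\infty$, and over $\Ki$ the Jacobian is the quotient of a split torus by a lattice. Let $\Lambda\cong\ZZ^g$ be the character group of this torus. The Abel--Jacobi map based at $P$ lifts, near $P$, to a map to the torus sending $P$ to $1$. For $\gamma\in\Lambda$ we denote by $\theta_\gamma$ the composition of this lift with $\gamma$. If $\xi$ is a $K$-rational uniformizer at $P$, then
\[
\theta_\gamma\in1+\xi\Ki[[\xi]],\qquad\theta_{\gamma+\gamma'}=\theta_\gamma\theta_{\gamma'} .
\]
As $\gamma$ runs over a basis of $\Lambda$, the forms $d\theta_\gamma/\theta_\gamma$ run over a basis of the regular differentials on $C_{\Ki}$.

Over $\Ci$ the curve $C$ is a Mumford curve. Each $\theta_\gamma$ extends to an invertible function on its Schottky covering, which the Schottky group multiplies by a character with values in $\Ci^\times$; see \cite[Chapter~VI]{GvdP80}. In characteristic $p$ these transcendental functions have algebraic expansions, by the classical relation between $p$-power torsion and logarithmic differentials (see \cite{Ser58}). We say that a rational function $h$ on $C_{\ol K}$ or $C_{\Ci}$ is \emph{$r$-admissible} if $h(P)=1$ and its divisor is divisible by $p^r$.

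\begin{lem}\label{lem:algebraic}
For each $r\ge1$, the series $\theta_\gamma$ and the $r$-admissible functions in $\ol K(C)$ have the same image in the quotient of $1+\xi\Ci[[\xi]]$ by its $p^r$-th powers.
\end{lem}
\begin{proof}
An $r$-admissible function $h$ is determined, up to a $p^r$-th power, by the class of $\mathrm{div}(h)/p^r$ in $J(\Ci)[p^r]=J(\ol K)[p^r]$. So the image of the $r$-admissible functions is the same over $\ol K$ and over $\Ci$, and it has at most $p^{rg}$ elements.

The $p^r$-th root of the character of $\theta_\gamma$ defines a line bundle on $C_{\Ci}$. A rational section of it with no zero or pole at $P$ gives a meromorphic function $G$ on the Schottky covering, which we normalize to have value $1$ at the chosen point above $P$. Then $\theta_\gamma/G^{p^r}$ descends to an $r$-admissible function. So the first image is contained in the second.

Finally, if $\gamma\notin p\Lambda$ then $d\theta_\gamma\ne0$, so $\theta_\gamma$ is not a $p$-th power. It follows that $\theta_\gamma$ is a $p^r$-th power only for $\gamma\in p^r\Lambda$, and the first image has exactly $p^{rg}$ elements.
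\end{proof}

Let $Q$ be the quotient of the local ring of $C$ at $P$ by the $M$-th power of its maximal ideal. We denote by $\fm$ the maximal ideal of $Q$ and of its extensions of scalars. Let $\cU\subset Q\otimes\Ki$ be the group of truncations of the $\theta_\gamma$, which is a quotient of $\Lambda/M\Lambda$. By Lemma \ref{lem:algebraic}, it is contained in $Q\otimes\ol K$ and stable under $\Aut(\ol K/K)$. Some regular differential does not vanish at $P$, so $\theta_\gamma-1$ is a uniformizer for some $\gamma$, and $\cU$ spans $Q\otimes\Ki$. Hence the $O_\infty$-module $\cB$ generated by $\cU$ is a lattice in $Q\otimes\Ki$.

The second half of the next proof follows the method of \cite[Section~2]{BGGP05}, with an additional argument in characteristic~$2$.

\begin{prop}\label{prop:recover}
Let $b\ge1$. Suppose that there are $K$-linear forms $l_0,\ldots,l_{M-1}$ on $Q$ such that, for each $j$:
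\begin{enumerate}[label=\alph*)]
\item\label{it:tri} $l_j$ vanishes on $\fm^{j+1}$ but not on $\fm^j$;
\item\label{it:int} $l_j(u)$ is integral over $A$ for each $u\in\cU$;
\item\label{it:inf} $|l_j(w)|\le q^b$ for each $w\in\cB\cap\fm^j$.
\end{enumerate}
Then $H(C)=O(b)$.
\end{prop}
\begin{proof}
We first modify the forms, one at a time and keeping \ref{it:tri} and \ref{it:int}, so that they are bounded by $q^b$ on all of $\cB$. Suppose that this has been done for $l_0,\ldots,l_{j-1}$. Since $\cB\cap\fm^j$ is a direct summand of $\cB$, the restriction of $l_j$ to $\fm^j$ extends to a $\Ki$-linear form $l$ bounded by $q^b$ on $\cB$. By \ref{it:tri}, we have $l_j-l=\sum_{i<j}c_il_i$ with $c_i\in\Ki$. Choose $a_i\in A$ with $c_i-a_i\in O_\infty$, and replace $l_j$ by $l_j-\sum_{i<j}a_il_i$.

We call an element of $\ol K$ \emph{small} if its height is $O(b)$. Boundedly many field operations on small elements give small elements. For each $j$, the set $l_j(\cU)$ is stable under $\Aut(\ol K/K)$, and its elements are integral over $A$ and of absolute value at most $q^b$. So they are small. In other words, the elements of $\cU$ have small coordinates in the basis $\beta_0,\ldots,\beta_{M-1}$ of $Q$ dual to the $l_j$. Since $\cU$ contains a basis and is closed under multiplication, Cramer's rule shows that the structure constants of $Q$ in the basis $\beta_j$ are small. By \ref{it:tri}, the element $\beta_1$ lifts to a uniformizer $\xi\in K(C)$ at $P$. The powers of $\beta_1$ have small coordinates, so the first $M$ coefficients of each $\theta_\gamma$, as a series in $\xi$, are small.

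We call a function or a differential \emph{good} if the first $M-20g$ coefficients of its expansion in $\xi$, counted from the leading one, are small. We now construct good functions $x,y$ of degree at most $20g$ with $K(C)=K(x,y)$. A regular differential vanishes at $P$ to order at most $2g-2$. The reduced echelon basis $\omega_1,\ldots,\omega_g$ of the regular differentials, listed by increasing order at $P$, is defined over $K$. It is obtained from the $d\theta_\gamma/\theta_\gamma$ by Gaussian elimination, so the coefficients of $1,\xi,\ldots,\xi^{M-2}$ in each $\omega_i/d\xi$ are small.

Suppose that $C_{\ol K}$ is not hyperelliptic. Then the ratios $\omega_i/\omega_1$ generate $K(C)$, so one of them, say $x$, is separating. The extension $K(C)/K(x)$ has degree at most $2g-2$. By the usual proof of the primitive element theorem, it is generated by a function $y=\sum_ia_i\omega_i/\omega_1$ with $a_i\in A$ of degree $O(1)$.

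Suppose that $C_{\ol K}$ is hyperelliptic, with involution $\iota$. Then $x=\omega_{g-1}/\omega_g$ is a separating function of degree~$2$. If $p$ is odd, we take $y=dx/\omega_g$, which has degree at most $2g+2$ and satisfies $\iota^*y=-y$.

If $p=2$, let $\partial_1,\partial_2$ be the first two Hasse derivatives with respect to $x$. They commute with multiplication by fourth powers. In terms of the Hasse derivatives $h',h^{[2]}$ with respect to a uniformizer at any point, we have
\begin{equation}\label{eq:hasse}
\partial_2h=\frac{h^{[2]}}{(x')^2}-\frac{h'\,x^{[2]}}{(x')^3}.
\end{equation}
By Lemma \ref{lem:algebraic}, the series $y_\gamma=\partial_2\theta_\gamma/\theta_\gamma$ are exactly the functions $\partial_2h/h$, for $h\in\ol K(C)$ a $2$-admissible function. Near each point, $h$ is a unit times a fourth power. So by \eqref{eq:hasse} the poles of $y_\gamma$ are bounded by the $K$-rational divisor $3(dx)_0+3(x)_\infty$, which has degree at most $6g+12$. The set of the $y_\gamma$ is stable under $\Aut(\ol K/K)$, and their coefficients lie in $\ol K\cap\Ki$, which is separable over $K$. Hence their span is defined over $K$, and its reduced echelon basis consists of good functions in $K(C)$. The product $h\cdot\iota^*h$ is a fourth power, since $\iota$ acts as $-1$ on $J$. Therefore
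\[
\iota^*y_\gamma=\frac{\partial_2(h^{-1})}{h^{-1}}=y_\gamma+\Big(\frac{\partial_1\theta_\gamma}{\theta_\gamma}\Big)^2,
\]
which differs from $y_\gamma$ when $\gamma\notin2\Lambda$. So some element $y$ of the echelon basis does not lie in $K(x)$, as required.

In all cases, the irreducible relation $\Psi(x,y)=0$ has degree $\deg y$ in the first variable and $\deg x$ in the second, and up to a scalar it is the only relation with at most these degrees. A polynomial in $x,y$ with these degrees has at most $800g^2$ poles, so it is zero if and only if it vanishes at $P$ to order larger than $800g^2$. Since $M-20g>1600g^2$, the coefficients of $\Psi$ are thus determined, up to a scalar, by a linear system of bounded size with small coefficients in $K$. Solving it and clearing denominators, we get $H(C)=O(b)$.
\end{proof}

\section{Finiteness of the dominated curves}\label{sec:finiteness}

Let $X=X_1(\fn)$ be the compactified coarse moduli curve over $K$ of Drinfeld $A$-modules of rank $2$ with a point of order $\fn$. We may assume $\deg\fn\ge1$. We uniformize $X$ by $\Gamma_1(\fn)\backslash\Omega$, sending $z$ to the Drinfeld module with lattice $\tilde\pi(A\fn z+A)$, together with the class of $\tilde\pi z$. We need four facts about $X$.

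\begin{enumerate}[label=(\Alph*)]
\item\label{it:tate} \emph{The cusp $\infty$ is $K$-rational, and the expansion in $t$ embeds $K(X)$ in the fraction field of $A[[t]]$.} Indeed, the above Drinfeld module is the Tate--Drinfeld module with parameter $t(\fn z)$. Its coefficients lie in $A[[t]]$, as do the series $t(az)$ for $0\ne a\in A$ (see \cite{Gek88}), and the marked point is $t^{-1}\prod_{a\ne0}(1-t(a\fn z)/t)\in t^{-1}A[[t]]$.

\item\label{it:GR} \emph{The Jacobian $J_X$ has split toric reduction at $\infty$, and the Abel--Jacobi map based at the cusp $\infty$ lifts to a map from $\Omega$ to the uniformizing torus. Its composition with a character $\alpha$ is an invertible $A$-periodic function $u_\alpha$, holomorphic at $\infty$, with $u_\alpha(\infty)=1$. The cochain $\varphi_\alpha$ of $u_\alpha$ lies in $\cH(\fn)$ and takes values in $\ZZ$, and the monodromy pairing satisfies $\langle\alpha,\alpha\rangle=I(\fn)\|\varphi_\alpha\|^2$.} This is proved in \cite[Sections~5 and~7]{GR96}.

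\item\label{it:drinfeld} \emph{If $B$ is an abelian subvariety of $J_X$ over $K$, there is a set $\cF$ of at most $\dim B$ newforms, with levels dividing the conductor of $B$, such that $\varphi_\alpha\in\bigoplus_{f\in\cF}\CC[V]f$ for each $\alpha$ in the period lattice of $B$.} Here the period lattice of $J_X$ is identified with the character group by the principal polarization. This follows from Drinfeld's reciprocity law (see \cite{Dri74} and \cite[Sections~4 and~8]{GR96}), by which each Hecke-isotypic part of the Tate module of $J_X$ is a sum of copies of one representation $\rho_f$. The set $\cF$ indexes the parts that meet the Tate module of $B$.

\item\label{it:genus} \emph{The genus of $X$ is at most $I(\fn)$.} Indeed, it is the first Betti number of $\Gamma_1(\fn)\backslash\cT$. The quotient $\PGL_2(A)\backslash\cT$ is a half-line with vertices $v_0,v_1,\ldots$, and for $i\ge1$ a vertex above $v_i$ has exactly one edge going to a vertex above $v_{i+1}$ (see \cite[Section~II.1.6]{Ser80}). So $\Gamma_1(\fn)\backslash\cT$ becomes a forest once we remove the edges above $v_0v_1$, and there are at most $I(\fn)$ of them.
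\end{enumerate}

Now let $\pi\colon X\to C$ be a non-constant $K$-morphism onto a curve of genus $g$, and put $P=\pi(\infty)\in C(K)$. The Jacobian $J$ of $C$ is a quotient of $J_X$, so it has split toric reduction at $\infty$, and Section \ref{sec:recover} applies. The map $\pi_*\colon J_X\to J$ lifts to the tori and induces a map $\pi^*$ on characters. For $\gamma\in\Lambda$ we have
\begin{equation}\label{eq:pullback}
\theta_\gamma\circ\pi=u_{\pi^*\gamma}\quad\text{in }\Ki[[t]],\qquad\qquad\langle\pi^*\gamma,\pi^*\gamma\rangle=\deg\pi\cdot\langle\gamma,\gamma\rangle ,
\end{equation}
by the functoriality of the Abel--Jacobi map and of the monodromy pairing.

\begin{lem}\label{lem:finiteplaces}
The coefficients of the series $\theta_\gamma\circ\pi$ are integral over $A$.
\end{lem}
\begin{proof}
Let $r\ge1$. By Lemma \ref{lem:algebraic}, there is an $r$-admissible $h\in\ol K(C)$ with $\theta_\gamma\circ\pi\equiv h\circ\pi$ modulo $t^{p^r}$. Fix a place $v$ of $\ol K$ not above $\infty$, and a number $\varrho<1$ in its value group. Let $\mathcal R$ be the Tate algebra of the disc $|t|_v\le\varrho$ over the completion of $\ol K$ at $v$. It is a principal ideal domain containing $A[[t]]$. By \ref{it:tate}, the function field of $C$ embeds in the fraction field of $\mathcal R$, and by properness we get a morphism $\operatorname{Spec}\mathcal R\to C$.

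The divisor of $h\circ\pi$ on $\operatorname{Spec}\mathcal R$ is then divisible by $p^r$. So $h\circ\pi=UG^{p^r}$, with $U\in\mathcal R^\times$ and $G$ in the fraction field, and we can normalize $U(0)=G(0)=1$. Hence $h\circ\pi\equiv U$ modulo $t^{p^r}$. As $U$ is a unit, its $j$-th coefficient has $v$-adic absolute value at most $\varrho^{-j}$. We conclude by letting $\varrho$ tend to $1$, since $r$ and $v$ are arbitrary.
\end{proof}

\begin{thm}\label{thm:height}
There is a constant $c=c(q,g)$ with the following property. If $\pi\colon X_1(\fn)\to C$ is a non-constant $K$-morphism onto a curve of genus $g\ge2$, and $\nu=\max\{1,\deg\pi/I(\fn)\}$, then
\[
H(C)\le c\,\nu\,(1+\log\nu)^{c}.
\]
\end{thm}
\begin{proof}
Put $H=H(C)$. By \cite[Expos\'e~IX, Section~12]{SGA7}, the group $\Lambda$ is the first homology group of the dual graph at $\infty$ of the minimal regular model of $C$, and the monodromy pairing is the one for which the edges are orthonormal. The simple cycles attached to a spanning tree form a basis $\gamma_1,\ldots,\gamma_g$ of $\Lambda$ with $\langle\gamma_i,\gamma_i\rangle\le\delta(C)$. Let $\Lambda_0$ be the set of their linear combinations with coefficients in $\{0,\ldots,M-1\}$. It has $M^g$ elements, and the truncations of the $\theta_\gamma$, for $\gamma\in\Lambda_0$, give all of $\cU$.

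By \ref{it:GR}, Equation \eqref{eq:pullback} and Lemma \ref{lem:conductor}, for $\gamma\in\Lambda_0$ we have
\[
\|\varphi_{\pi^*\gamma}\|^2\le\nu\,\langle\gamma,\gamma\rangle\le\nu\,(gM)^2\delta(C)=O(\nu H).
\]
By \ref{it:drinfeld}, applied to the image of $J$ in $J_X$, and by Lemma \ref{lem:conductor}, these cochains involve at most $g$ newforms, whose levels have degree $O(H)$. So they are all $D$-bounded, for some $D=O(\nu H)$.

Let $e$ be the order in $t$ of the pullback of a uniformizer at $P$. For $w\in Q$ and $0\le j<M$, define $l_j(w)$ as the coefficient of $t^{ej}$ in $w\circ\pi$. These forms are well defined and $K$-linear, and they satisfy Condition \ref{it:tri} of Proposition \ref{prop:recover}. Condition \ref{it:int} follows from Lemma \ref{lem:finiteplaces}.

To check Condition \ref{it:inf}, let $w\in\cB\cap\fm^j$ with $l_j(w)\ne0$. Then $w$ is the truncation of a sum $\sum_{\gamma\in\Lambda_0}\lambda_\gamma\theta_\gamma$ with $\lambda_\gamma\in O_\infty$. By \eqref{eq:pullback}, the function $\sum_\gamma\lambda_\gamma u_{\pi^*\gamma}$ has leading term $l_j(w)t^{ej}$, and each $u_{\pi^*\gamma}$ is congruent to $1$ modulo $t^e$. So Proposition \ref{prop:leading} gives Condition \ref{it:inf} with $b=\sqrt D(\log D)^{O(1)}$.

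Proposition \ref{prop:recover} now yields
\[
H\le\sqrt{\nu H}\,(\log D)^{O(1)},\qquad\text{that is,}\qquad H\le\nu\,(\log D)^{O(1)} .
\]
Multiplying by $\nu$, we find $D\le\nu^2(\log D)^{O(1)}$. Hence $\log D=O(1+\log\nu)$, and the theorem follows.
\end{proof}

\begin{thm}\label{thm:finite}
For each prime power $q$ and each $g\ge2$, there are only finitely many $K$-isomorphism classes of curves $C$ of genus $g$ over $K=\FF_q(T)$ admitting a non-constant separable $K$-morphism $X_1(\fn)\to C$ for some $\fn$.
\end{thm}
\begin{proof}
If $\pi$ is separable, the Riemann--Hurwitz formula and \ref{it:genus} give $(g-1)\deg\pi\le I(\fn)$. So $\nu=1$, and $H(C)\le c$ by Theorem \ref{thm:height}. Only finitely many curves of genus $g$ have height at most~$c$.
\end{proof}

\begin{rem}
Suppose that $C$ is dominated by $X_1(\fn)$, and compose with the relative Frobenius morphism $C\to C^{(p^k)}$. The degree is multiplied by $p^k$, and $\delta(C^{(p^k)})=p^k\delta(C)\ge p^k$. So the curves $C^{(p^k)}$ are pairwise non-isomorphic, and separability cannot be omitted from Theorem \ref{thm:finite}. By Lemma \ref{lem:conductor}, their heights grow at least like $p^k$, so the exponent of $\nu$ in Theorem \ref{thm:height} cannot be lowered. On the other hand, the proof of Theorem \ref{thm:finite} applies to morphisms of bounded inseparable degree, since $\nu$ is then bounded.
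\end{rem}

\begin{thebibliography}{BGGP05}

\bibitem[ABS15]{ABS15} C. Aistleitner, I. Berkes and K. Seip, \emph{GCD sums from Poisson integrals and systems of dilated functions}, J. Eur. Math. Soc. 17 (2015), 1517--1546.

\bibitem[BGGP05]{BGGP05} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez and B. Poonen, \emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. 127 (2005), 1325--1387.

\bibitem[Cas73]{Cas73} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. 201 (1973), 301--314.

\bibitem[Del73]{Del73} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, in: Modular functions of one variable II, Lecture Notes in Math. 349, Springer, 1973, 501--597.

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[DM69]{DM69} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969), 75--109.

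\bibitem[Dri74]{Dri74} V. G. Drinfeld, \emph{Elliptic modules}, Math. USSR-Sb. 23 (1974), 561--592.

\bibitem[Gek88]{Gek88} E.-U. Gekeler, \emph{On the coefficients of Drinfeld modular forms}, Invent. Math. 93 (1988), 667--700.

\bibitem[Gek95]{Gek95} E.-U. Gekeler, \emph{Improper Eisenstein series on Bruhat--Tits trees}, Manuscripta Math. 86 (1995), 367--391.

\bibitem[GG03]{GG03} E. Gonz\'alez-Jim\'enez and J. Gonz\'alez, \emph{Modular curves of genus 2}, Math. Comp. 72 (2003), 397--418.

\bibitem[GR96]{GR96} E.-U. Gekeler and M. Reversat, \emph{Jacobians of Drinfeld modular curves}, J. Reine Angew. Math. 476 (1996), 27--93.

\bibitem[GvdP80]{GvdP80} L. Gerritzen and M. van der Put, \emph{Schottky groups and Mumford curves}, Lecture Notes in Math. 817, Springer, 1980.

\bibitem[Iha75]{Iha75} Y. Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975, 161--202.

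\bibitem[Kan86]{Kan86} E. Kani, \emph{Bounds on the number of non-rational subfields of a function field}, Invent. Math. 85 (1986), 185--198.

\bibitem[LR17]{LR17} M. Lewko and M. Radziwi\l\l, \emph{Refinements of G\'al's theorem and applications}, Adv. Math. 305 (2017), 280--297.

\bibitem[P\'al10]{Pal10} A. P\'al, \emph{The Manin constant of elliptic curves over function fields}, Algebra Number Theory 4 (2010), 509--545.

\bibitem[Pap02]{Pap02} M. Papikian, \emph{On the degree of modular parametrizations over function fields}, J. Number Theory 97 (2002), 317--349.

\bibitem[Sch97]{Sch97} A. Schweizer, \emph{Hyperelliptic Drinfeld modular curves}, in: Drinfeld modules, modular schemes and applications, World Scientific, 1997, 330--343.

\bibitem[Ser58]{Ser58} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

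\bibitem[Ser80]{Ser80} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\end{thebibliography}

\end{document}
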